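\documentclass[reqno]{amsart}
\usepackage[margin=1.1in]{geometry}
\usepackage{amssymb,mathrsfs,hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\LL}{\mathscr L}
\newcommand{\E}{\mathbf E}
\newcommand{\PP}{\mathbf P}
\newcommand{\R}{\mathbb R}
\newcommand{\T}{\mathbb T}
\newcommand{\Z}{\mathbb Z}
\newcommand{\bC}{\mathbf C}
\newcommand{\sC}{\mathsf C}
\newcommand{\sA}{\mathsf A}
\newcommand{\sD}{\mathsf D}
\newcommand{\sQ}{\mathsf Q}
\newcommand{\cN}{\mathcal N}
\newcommand{\cR}{\mathcal R}
\newcommand{\cM}{\mathcal M}
\newcommand{\cE}{\mathcal E}
\newcommand{\eps}{\varepsilon}
\newcommand{\1}{\mathbf 1}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\Law}{\operatorname{Law}}
\newcommand{\Id}{\mathrm{Id}}
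\newcommand{\Wick}[1]{{:}\,#1\,{:}}
\newcommand{\tn}[1]{|\!|\!|#1|\!|\!|}
\newcommand{\step}[2]{\medskip\noindent\textsc{Step #1} (#2)\ }
\allowdisplaybreaks

\begin{document}

\title[Optimal large $N$ rates for the $O(N)$ linear sigma model]{Large $N$ limit of the $O(N)$ linear sigma model dynamics:\\ optimal rates, uniformly in time and volume}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We consider the stochastic quantization of the $O(N)$ linear sigma model on two-dimensional tori, for any mass and any coupling. We prove that the local distance between the $\R^N$-valued solution and its mean-field approximation has moments bounded independently of $N$, of time, of the size of the torus and of the initial condition. For i.i.d.\ initial data, each component stays within $N^{-1/2}$ of the solution to the mean-field SPDE, while the joint law of $k$ components stays within $k/N$ of the product law in Wasserstein distance of any finite order. Both rates are uniform in time and volume, and both are attained. The bound $k/N$ carries over to the invariant measures and to their infinite volume limits.
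\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

This paper concerns the large $N$ behaviour of the system
\begin{equation}\label{e:Phi}
\LL\Phi_i=-\frac\lambda N\Big(\sum_{j=1}^N\Wick{\Phi_j^2\Phi_i}+b\,\Phi_i\Big)+\xi_i,\qquad \Phi_i(0)=\phi_i,\qquad 1\le i\le N,
\end{equation}
on $\T^2_L=(\R/L\Z)^2$ with $L\ge1$. Here $\LL=\partial_t-\Delta+m$, the parameters are $m,\lambda>0$ and $b\in\R$, and the $\xi_i$ are independent space-time white noises. Wick products refer to the stationary solutions of $\LL Z_i=\xi_i$, whose law at a fixed time is the Gaussian free field $\nu=\cN(0,\frac12(m-\Delta)^{-1})$. Thus, if a subscript $\delta$ denotes mollification and $|\cdot|$ is the Euclidean norm on $\R^N$, the sum in \eqref{e:Phi} is the limit of $(|\Phi_\delta|^2-(N+2)\E Z_{1,\delta}^2)\Phi_{i,\delta}$. For $b=0$ this is the Langevin dynamics of the $O(N)$ linear sigma model. The parameter $b$ allows us to treat arbitrary real masses, see Remark~\ref{r:mass}.

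We fix a small $\kappa\in(0,\frac1{100}]$ and take initial data in the Besov space $\bC^{-\kappa}$, independent of the noise at positive times. Then \eqref{e:Phi} has a unique global solution in the sense of Da Prato and Debussche. See \cite{DD03,MW17} for $N=1$ and \cite[Lemma 2.2 and Appendix B]{SSZZ} for general $N$; the values of $\lambda,b,L$ play no role in these arguments.

Shen, Smith, Zhu and Zhu \cite{SSZZ} identified the limit of \eqref{e:Phi} as the mean-field SPDE
\begin{equation}\label{e:MF}
\LL\Psi=-\lambda\mu\Psi+\xi,\qquad \mu=\E[\Psi^2-Z^2].
\end{equation}
Their main result \cite[Theorem 1.1]{SSZZ} is stated on a fixed torus and a fixed time interval, for asymptotically i.i.d.\ data with all moments finite. It gives convergence of each component in probability in $C([0,T];\bC^{-1})$ and, for exchangeable data, in mean square in $L^2$ at each positive time. It does not give a rate. Our aim is to obtain the optimal rates, for all times and volumes and with no smallness condition.

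Let $\mu^\pi$ be the deterministic function $\mu$ in \eqref{e:MF} when $\Psi(0)$ has law $\pi$. We compare $\Phi$ with the solution of the decoupled linear system
\begin{equation}\label{e:Psi}
\LL\Psi_i=-\lambda\mu^\pi\Psi_i+\xi_i,\qquad\Psi_i(0)=\phi_i.
\end{equation}
Fields are viewed as periodic on $\R^2$, and $B$ denotes an arbitrary open ball of radius one. The first theorem makes no assumption on the size or structure of the initial condition.

\begin{theorem}[Large $N$ limit for arbitrary initial data]\label{t:1}
For every $p\in[1,\infty)$ there are $C,c>0$, depending only on $m,\lambda,b,p$, with the following property. Let $N\ge1$, $L\ge1$, let $\phi\in(\bC^{-\kappa})^N$ be deterministic, and take $\pi=\frac1N\sum_i\delta_{\phi_i}$. Then
\begin{equation}\label{e:t1}
\sup_{t>0}\ \E\int_B\Big(\sum_{i=1}^N|\Phi_i(t,x)-\Psi_i(t,x)|^2\Big)^{p/2}dx\le C.
\end{equation}
Moreover, for $t\ge2$,
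\begin{equation}\label{e:gen}
\frac1N\sum_{i=1}^N\E\|\Phi_i(t)-Z_i(t)\|_{L^2(B)}^2\le C\big(N^{-1}+e^{-ct}\big).
\end{equation}
\end{theorem}

Note that the sum in \eqref{e:t1} is not divided by $N$. By \eqref{e:gen}, a typical component approaches the free dynamics at a rate that does not depend on how the system was started.

Our second theorem concerns i.i.d.\ data. We assume that their law $\pi$ has a finite second moment in $\bC^{-\kappa}$ and that, with $S_t=e^{t(\Delta-m)}$,
\begin{equation}\label{e:data}
\sup_{0<t\le1}\ \sup_x\ t^\kappa\|S_t\phi_1(x)\|_{L^r(\Omega)}\le A_r<\infty\qquad\text{for all }r<\infty.
\end{equation}
On a fixed torus this holds for every initial law allowed in \cite[Theorem 1.1]{SSZZ}. For the free field, or for bounded data, it holds with $A_r$ independent of $L$. For two laws of $\R^k$-valued distributions, set
\[
\mathbb W_{p,a}(\nu_1,\nu_2)=\inf\Big\{\big(\E\|X_1-X_2\|^p_{H^a(B;\R^k)}\big)^{1/p}:\ X_1\sim\nu_1,\ X_2\sim\nu_2\Big\}.
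\]

\begin{theorem}[Optimal rates for independent initial data]\label{t:2}
Let the $\phi_i$ be i.i.d.\ with law $\pi$ satisfying \eqref{e:data}, and let $p\in[1,\infty)$ and $a\in[0,1)$. There is $C$, depending only on $m,\lambda,b,p,a$ and $(A_r)$, such that for all $L\ge1$ and $1\le i,k\le N$,
\begin{gather}
\sup_{T\ge0}\ \E\sup_{T\le t\le T+1}\|\Phi_i(t)-\Psi_i(t)\|^p_{\bC^{1/2}(B)}\le CN^{-p/2},\label{e:strong}\\
\sup_{t\ge0}\ \mathbb W_{p,a}\Big(\Law\big(\Phi_1(t),\dots,\Phi_k(t)\big),\ \Law\big(\Psi_1(t)\big)^{\otimes k}\Big)\le C\,\frac kN.\label{e:weak}
\end{gather}
\end{theorem}

The coupling through the common noise gives only $\sqrt{k/N}$ in \eqref{e:weak}. Neither estimate can be improved.

\begin{theorem}[Lower bounds]\label{t:3}
Let $L=1$, $b=0$ and $\phi_i=Z_i(0)$, so that $\Psi_i=Z_i$. There are $t_*,c>0$, depending only on $m,\lambda$, such that for all $1\le k\le N$,
\[
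\mathbb W_{1,0}\Big(\Law\big(\Phi_1(t_*),\dots,\Phi_k(t_*)\big),\nu^{\otimes k}\Big)\ge c\,\frac kN,\qquad \E\|\Phi_1(t_*)-\Psi_1(t_*)\|_{L^2(B)}^2\ge\frac cN .
\]
\end{theorem}

Let $\nu^N$ be the invariant measure of \eqref{e:Phi}, and let $\nu^N_k$ be the law of its first $k$ components.

\begin{corollary}[Large $N$ limit of the invariant measures]\label{c:inv}
For $p\in[1,\infty)$ and $a\in[0,1)$ we have $\mathbb W_{p,a}(\nu^N_k,\nu^{\otimes k})\le Ck/N$, with $C$ independent of $k,N,L$. The same bound holds for every limit point of $\nu^N$ as $L\to\infty$, with $\nu$ the free field on $\R^2$.
\end{corollary}

For $L=1$ and $a=1-\kappa$, the distance $\mathbb W_{2,a}$ dominates the $\bC^{-\kappa}$-Wasserstein distance used in \cite[Theorem 1.2]{SSZZ}. That theorem gives the rate $N^{-1/2}$ for one component at large mass, and this rate was expected there to be optimal. Corollary~\ref{c:inv} shows that it is not.

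\begin{remark}[Arbitrary real mass]\label{r:mass}
Consider $(\partial_t-\Delta+M)\Phi_i=-\frac\lambda N\sum_j\Wick{\Phi_j^2\Phi_i}+\xi_i$ with $M\in\R$ and Wick ordering relative to a fixed mass $m_0>0$. Let $p^L$ be the heat kernel of $\T_L^2$ and put $d_L(m)=\int_0^\infty(e^{-2mr}-e^{-2m_0r})p^L_{2r}(0)\,dr$. If $m=M+\lambda d_L(m)$, a change of Wick ordering turns this equation into \eqref{e:Phi} with $b=2d_L(m)$. The function $d_L$ is decreasing, at least $\frac1{8\pi}\log(m_0/m)$ for $m\le m_0$, and nonpositive for $m\ge m_0$. Hence there is a unique root $m$. It stays in a compact subset of $(0,\infty)$ for $L\ge1$ and converges as $L\to\infty$. Our constants are locally uniform in $(m,\lambda,b)$, so Theorems~\ref{t:1}, \ref{t:2} and Corollary~\ref{c:inv} cover every real $M$, including deep double wells.
\end{remark}

We do not obtain the analogue of \eqref{e:weak} for $a=1$, in total variation, or in relative entropy. We also do not construct the dynamics on $\R^2$: all dynamical statements are made on tori, with constants independent of $L$.

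\subsection{Large $N$ problem: earlier work}
The analysis of \cite{SSZZ} was continued in \cite{SZZ1}, in three dimensions, and in \cite{SZZ2}, for the $1/N$ expansion of invariant observables. Both works are in finite volume and in a perturbative regime. Delgadino and Smith \cite{DS} removed these restrictions for the two-dimensional invariant measures. Using Talagrand's inequality, they obtained the rate $N^{-1/2}$ for a marginal of any infinite volume limit, and they suggested that the optimal rate is $N^{-1}$. Corollary~\ref{c:inv} and Remark~\ref{r:mass} give that upper bound.

On the dynamical side, Liu, Liu and Oh \cite{LLO} proved the mean-field limit of the hyperbolic model on bounded time intervals. Their rate $N^{-1/2}$ holds locally in time, and on any bounded interval for Gibbs data. Czernik \cite{Cz} proved that, at unit mass and within a moment class, $\nu$ is the only invariant measure of \eqref{e:MF}. Relaxation of \eqref{e:MF} to $\nu$ was proved in \cite[Lemma 5.3]{SSZZ} for large mass. Theorem~\ref{t:mf} below gives it for all $m,\lambda>0$, uniformly in the volume.

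\subsection{Mean field limits and the ideas of the proof}
Like \cite{SSZZ}, we use the synchronous coupling of \cite{Sz} and energy estimates for the whole vector of components. For finite-dimensional diffusions, the order $k/N$ for marginals was discovered by Lacker \cite{La} and made uniform in time in \cite{LLF}. Weak errors of order $1/N$, uniform in time, were obtained in \cite{DT}. These results do not cover renormalized interactions. Our argument has three parts.

The first is an estimate on $\mu^\pi$ that is uniform in $\pi$ and $L$. A maximum principle, in the spirit of \cite{MoW}, gives a bound independent of the data. A free energy for the two-point function then decays at the rate $m$, whatever the coupling. As in \cite{Ch,NWS}, the reason is that the interaction is convex in the law. We turn this extensive estimate into a pointwise one by comparison with a torus of size proportional to $t$. This is the Holley--Stroock--Zegarlinski strategy, used for $\Phi^4_2$ in \cite{BDW}.

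The second part is a weighted energy inequality for $\Phi-\Psi$. It yields a bound on bounded time intervals that is uniform in the data. At large times it is contractive wherever $N^{-1/2}(\Phi-\Psi)$ is small. This smallness holds with overwhelming probability, as one sees by restarting the mean-field equation from the current state of the system.

The third part gives the rate $k/N$. An orthogonality argument going back to Hoeffding \cite{Ho} shows that the error in the drift, conditioned on $k$ components, is of order $k/N$. Gaussian smoothing and an inequality of Peyre \cite{Pe} and Ledoux \cite{Le} convert this into a Wasserstein bound.

\subsection{Structure of the paper}
Section~\ref{s:mf} treats the mean-field SPDE. Theorem~\ref{t:1} is proved in Section~\ref{s:dyn} and Theorem~\ref{t:2} in Section~\ref{s:marg}. Section~\ref{s:opt} contains the proofs of Theorem~\ref{t:3} and Corollary~\ref{c:inv}. Notation and standard estimates are collected in Appendix~\ref{s:app}.

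\section{Long time behaviour of the mean-field SPDE}\label{s:mf}

Throughout the paper, $\tau=\tau(t)=t\wedge1$ and $\ell(t)=\log(e/\tau(t))$. In this section, constants depend only on $m,\lambda$ unless stated otherwise. We write $S_t(x-y)$ for the kernel of $S_t$ on $\T^2_L$, so that
\[
\|S_r(x-\cdot)\|_{L^2}^2=S_{2r}(0)\lesssim e^{-2mr}/\tau(r).
\]
The covariance of $\nu$ is $\sC=\int_0^\infty S_{2r}\,dr$. It satisfies $1+\sC(x)\simeq1+\log_+(1/\mathrm{dist}(x,L\Z^2))$.

Given $\mu$, let $U_{t,s}$ be the propagator of $\LL+\lambda\mu$. By the Feynman--Kac formula,
\begin{equation}\label{e:FK}
U_{t,s}(x,y)=S_{t-s}(x-y)\,\mathbb E\exp\Big(-\lambda\int_s^t\mu_r(W_r)\,dr\Big),
\end{equation}
where $W$ is a Brownian bridge from $y$ to $x$. The solution of the linear equation with datum $\psi$ is $\Psi=U_{t,0}\psi+G$, where $G(t)=\int_0^tU_{t,s}\,\xi(ds)$. Thus \eqref{e:MF} reads
\begin{equation}\label{e:fix}
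\mu=q+\gamma,\qquad q_t(x)=\int(U_{t,0}\psi)^2(x)\,\pi(d\psi),\qquad\gamma_t(x)=\int_0^t\|U_{t,s}(x,\cdot)\|_{L^2}^2ds-\int_0^\infty S_{2r}(0)\,dr.
\end{equation}
The two divergent integrals in $\gamma$ are subtracted under the integral sign, with $r=t-s$. We look for $\mu$ continuous on $(0,\infty)\times\T^2_L$, with $t^{2\kappa}\mu_t$ bounded near $t=0$.

\begin{theorem}\label{t:mf}
Let $\pi$ have a finite second moment in $\bC^{-\kappa}$. Then \eqref{e:fix} has a unique solution. There are $C,c>0$, independent of $\pi$ and $L$, such that
\begin{gather}
0\le q_t\le C\tau^{-1}e^{-ct},\qquad|\gamma_t|\le C\ell(t)e^{-ct},\label{e:qg}\\
0\le U_{t,s}(x,y)\le CS_{t-s}(x-y),\label{e:U}\\
\E\Big|G(t,x)-\int_{t-T}^tS_{t-s}\,\xi(ds)(x)\Big|^2\le Ce^{-cT}\qquad(t\ge T\ge2).\label{e:sync}
\end{gather}
Moreover $\|\mu_t\|_\infty\le C_A\tau^{-2\kappa}e^{-ct}$, where $C_A$ depends in addition only on
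$A=\sup_{t\le1,\,x}t^\kappa\|S_t\psi(x)\|_{L^2(\pi)}$.
\end{theorem}

\subsection{Bounds independent of the initial law}

\begin{lemma}\label{l:apriori}
Equation \eqref{e:fix} has a unique solution. It satisfies $q_t\lesssim\tau^{-1}$, $|\gamma_t|\lesssim\ell(t)$ and $\|\mu_t\|_\infty\le C_A\tau^{-2\kappa}$.
\end{lemma}

\begin{proof}
\step{1}{Local solutions}
Let $\|\mu\|_*=\sup_{t\le T}t^{2\kappa}\|\mu_t\|_\infty$. Suppose that $\|\mu\|_*,\|\mu'\|_*\le M$ and that $MT^{1-2\kappa}$ is small. Duhamel's formula for $U_{t,0}\psi$, in the norm defining $A$, gives $\|q\|_*\le4A^2$ and $\|q-q'\|_*\lesssim A^2T^{1-2\kappa}\|\mu-\mu'\|_*$. By \eqref{e:FK},
\[
|\gamma_t-\gamma_t'|\lesssim\int_0^t\frac1{t-s}\int_s^t\|\mu_r-\mu'_r\|_\infty\,dr\,ds\lesssim t^{1-2\kappa}\|\mu-\mu'\|_*.
\]
Also $|\gamma_t|\lesssim\ell(t)$ when $\mu=0$. Hence $\mu\mapsto q+\gamma$ is a contraction on a ball, with radius and $T$ depending only on $A,m,\lambda$. The same estimates, with the past of $\mu$ frozen, extend the solution as long as it remains bounded. It remains to prove the bounds on $q$ and $\gamma$ on any compact interval of existence $[0,T]$. Put
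\[
M=1\vee\sup_{t\le T}\sup_x\tau(t)\mu_t(x)<\infty.
\]

\step{2}{Lower bound}
For $0\le t_0<t$, write $\mu_t=Q^{t_0}_t+\gamma^{t_0}_t$, where
\[
Q_t^{t_0}(x)=q_t(x)+\int_0^{t_0}\|U_{t,s}(x,\cdot)\|_{L^2}^2ds\ge0.
\]
Let $\delta\le\min(t-t_0,\tau(t)/2M)$. Then $\mu\le1/\delta$ on $[t-\delta,t]$, and \eqref{e:FK} gives
\begin{equation}\label{e:low}
\gamma_t^{t_0}\ge\int_0^\delta(e^{-2\lambda r/\delta}-1)S_{2r}(0)\,dr-\int_\delta^\infty S_{2r}(0)\,dr\ge-C\log(e/\delta).
\end{equation}
In particular, $\mu_t\ge\gamma_t\ge-C\log(eM/\tau(t))$.

\step{3}{Upper bound}
Fix $t\le T$. Put $\Lambda=\log(eM/\tau(t))$, $\delta'=\tau(t)/(2\sqrt M)$ and $t_0=t-\delta'$, so that $\Lambda\delta'\lesssim1$. Applying \eqref{e:low} with $\delta=\tau(t)/4M$ gives $\gamma^{t_0}_r\ge-C\Lambda$ for $r\in[t-\delta'/2,t]$. The function $Q=Q^{t_0}$ is an integral of squares of solutions to $(\LL+\lambda\mu)u=0$. On this time interval it therefore satisfies, in the weak sense,
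\[
(\partial_t-\Delta)Q\le-2(m+\lambda\mu)Q\le-2\lambda Q(Q-C\Lambda).
\]
By the comparison principle, $Q_t\le(\lambda\delta')^{-1}+C\Lambda\lesssim\sqrt M/\tau(t)$. Since $\mu\ge-C\Lambda$ on $[t_0,t]$, we also have
\[
\gamma_t^{t_0}\le\int_0^{\delta'}(e^{C\Lambda r}-1)S_{2r}(0)\,dr\lesssim1.
\]
Thus $M\lesssim\sqrt M$, and so $M\lesssim1$. It follows that $\gamma_t\ge-C\ell(t)$ and $q_t=\mu_t-\gamma_t\lesssim1/\tau$. Finally, $\gamma_t\le\mu_t\lesssim1$ for $t\ge1$. For $t\le1$, the bound $\mu\ge-C\ell$ and \eqref{e:FK} give $\gamma_t\lesssim\int_0^t(t-s)^{-1}\int_s^t\ell(r)\,dr\,ds\lesssim1$.
\end{proof}

Let $K_t(x,y)=\E[\Psi(t,x)\Psi(t,y)]$ and $D_t(x,y)=K_t(x,y)-\sC(x-y)$. Then $\mu_t(x)=D_t(x,x)$, and on $\T^2_L\times\T^2_L$,
\begin{equation}\label{e:D}
(\partial_t-\Delta_{x,y}+2m)D=-\lambda\big(\mu(x)+\mu(y)\big)K.
\end{equation}
For $t>0$ the right side is bounded by a multiple of $1+\sC(x-y)$, so $D_t$ and $\mu_t$ are Lipschitz. The product $\mu\Psi$ is therefore classical. When $\pi$ has all moments, the uniqueness statement in \cite[Theorem 3.6]{SSZZ} identifies $\Psi$ with the solution constructed there.

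These bounds are uniform away from $t=0$:
\begin{equation}\label{e:Dbd}
\|D_t\|_\infty\lesssim1\quad(t\ge1),\qquad\|\nabla D_t\|_\infty\lesssim1\quad(t\ge2).
\end{equation}
Indeed, take $t_0=t-\frac12$. The data and the noise before $t_0$ contribute at most $\|Q_t^{t_0}\|_\infty$ to $|K_t|$, and this is bounded by \eqref{e:low}. The later noise contributes $\int_0^{1/2}(1+O(r))S_{2r}(x-y)\,dr$. This proves the first bound. The second follows from Duhamel's formula for \eqref{e:D}.

\subsection{Decay of the free energy}

\begin{lemma}\label{l:free}
For $t\ge3$ we have $\|\mu_t\|_\infty\lesssim Le^{-mt/4}$.
\end{lemma}

\begin{proof}
Write $H=m-\Delta$ and identify kernels with operators on $L^2(\T_L^2)$, so that $\sC=\frac12H^{-1}$.

\step{1}{Regularity and nondegeneracy}
For $t\ge1$, both $D_t$ and the right side of \eqref{e:D} have $L^2$ norm $O(L^2)$. Maximal $L^2$ regularity for the heat equation gives
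\begin{equation}\label{e:H2}
\int_t^{t+1}\|D_s\|_{H^2}^2ds\lesssim L^4\qquad(t\ge2).
\end{equation}
We claim that $K_t\ge cH^{-1}$ as operators for $t\ge2$. Let $f_r=U^*_{t,t-r}f$ for $0\le r\le1$. Since $\mu$ is bounded,
\[
\frac d{dr}\langle f_r,H^{-1}f_r\rangle\ge-C\|f_r\|_{L^2}^2,\qquad\|f_1\|_{L^2}^2\lesssim\int_0^1\|f_r\|_{L^2}^2dr.
\]
Hence $\langle f,H^{-1}f\rangle\lesssim\int_0^1\|f_r\|_{L^2}^2dr\le\langle f,K_tf\rangle$, as claimed.

\step{2}{A coercivity inequality}
Let $\Pi$ project onto the Fourier modes with index in $\{-n,\dots,n\}^2$. On its range, put
\[
P=\Pi K\Pi,\qquad P_0=\Pi\sC\Pi,\qquad E=P-P_0,\qquad d(x)=E(x,x),
\]
and define
\[
F=\tr(HE)-\tfrac12\log\det(PP_0^{-1})+\tfrac\lambda2\|d\|_{L^2}^2\ \ge\ \tfrac\lambda2\|d\|_{L^2}^2.
\]
This is a convex function of $P$ that vanishes at $P_0$. Its gradient is $V=H-\frac12P^{-1}+\lambda\Pi d\,\Pi$. Convexity and the identity $H-\frac12P^{-1}=HEP^{-1}$ give
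\begin{equation}\label{e:conv}
F\le\tr(VE)=\tr(HEP^{-1}E)+\lambda\|d\|_{L^2}^2.
\end{equation}
In particular, $\tr(VE)\ge m\|EP^{-1/2}\|_{HS}^2$. Set $\mathcal I=\tr(VPV)$. By Cauchy--Schwarz,
\[
\tr(VE)\le\mathcal I^{1/2}\|EP^{-1/2}\|_{HS}\le\big(\mathcal I\,\tr(VE)/m\big)^{1/2}.
\]
Therefore $mF\le\mathcal I$.

The restriction to the diagonal maps $H^{3/2}(\T_L^4)$ to $L^2(\T_L^2)$, with norm bounded uniformly in $L\ge1$. Together with \eqref{e:conv} and $P^{-1}\lesssim H$, this shows that $F\lesssim\|D\|_{H^2}^2$.

\step{3}{Dissipation}
Projecting \eqref{e:D} gives
\[
\dot P=-VP-PV-\lambda(\cR+\cR^*),\qquad\cR=\Pi(\mu-d)\Pi P+\Pi\mu(1-\Pi)D\Pi.
\]
Hence
\[
\dot F=-2\mathcal I-2\lambda\tr(V\cR)\le-mF+\lambda^2\|\cR P^{-1/2}\|_{HS}^2.
\]
Let $n\to\infty$ with $L$ fixed. The restriction estimate gives $\|\mu-d\|_{L^2}\le C_Ln^{-1/2}\|D\|_{H^2}$. By \eqref{e:Dbd} and the $L^1$ bound on the Dirichlet kernel, $P(x,x)\le C_L\log^4n$. Thus
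\[
\|\cR P^{-1/2}\|_{HS}^2\lesssim\int(\mu-d)^2(x)P(x,x)\,dx+\|(1-\Pi)DH^{1/2}\|_{HS}^2\le C_L\frac{\log^4n}n\|D\|_{H^2}^2.
\]
By \eqref{e:H2}, this tends to zero locally in $L^1(dt)$, and there is $s\in[2,3]$ with $\|D_s\|_{H^2}^2\lesssim L^4$. Integrating from $s$ and passing to the limit, we find $\|\mu_t\|_{L^2}^2\lesssim L^4e^{-mt}$ for almost every $t\ge3$. By continuity this holds for all $t\ge3$. Finally, \eqref{e:Dbd} implies $\|\mu_t\|_\infty^4\lesssim\|\mu_t\|_{L^2}^2$.
\end{proof}

\subsection{Removing the volume dependence}

\begin{proof}[Proof of Theorem~\ref{t:mf}]
\step{1}{Comparison with a smaller torus}
Let $1\le L'\le L$. Let $\chi$ be a smooth cutoff equal to $1$ on $[-L'/4,L'/4]^2$ and supported in $(-L'/2,L'/2)^2$. Consider the mean-field equation on $\T^2_{L'}$, started from the law of the periodic extension of $\chi\Psi(1)$, and denote its objects by $\mu',K',\sC'$. Put $\mathsf E_t=K_{1+t}-K'_t$ and $\mathsf e_t=\mu_{1+t}-\mu'_t$. On $\R^2\times\R^2$,
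\[
\big(\partial_t-\Delta_{x,y}+2m+\lambda\mu'(x)+\lambda\mu'(y)\big)\mathsf E=-\lambda\big(\mathsf e(x)+\mathsf e(y)\big)K_{1+t}+\sum_{n\in\Z^2\setminus\{0\}}(\delta_{Ln}-\delta_{L'n})(x-y).
\]
Moreover $\mathsf e_t(x)=\mathsf E_t(x,x)-(\sC-\sC')(0)$, and the last term is $O(e^{-cL'})$.

Since $\mu'\ge-C\ell$, the propagator of the operator on the left is dominated by $Ce^{C(t-s)}e^{(t-s)\Delta}$. Let $\mathsf l(x,y)=1+\sC(x-y)+\sC'(x-y)$ and $\varphi(x,y)=e^{|x|}+e^{|y|}$. By \eqref{e:Dbd}, and since $\mathsf E_0$ vanishes on $[-L'/4,L'/4]^4$,
\[
|K_{1+t}|\lesssim\mathsf l,\qquad|\mathsf E_0|\lesssim e^{-L'/4}\varphi\,\mathsf l.
\]
Cauchy--Schwarz gives $e^{r\Delta}(\varphi\,\mathsf l)(x,x)\lesssim\ell(r)e^{Cr+|x|}$. The Dirac masses contribute $O(e^{Ct-cL'})$ on the diagonal. Hence $e(t)=\sup_xe^{-|x|}|\mathsf e_t(x)|$, which is locally integrable, satisfies
\[
e(t)\lesssim\ell(t)e^{Ct-cL'}+\int_0^t\ell(t-s)e^{C(t-s)}e(s)\,ds.
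\]
Gronwall's inequality yields $e(t)\lesssim e^{Ct-cL'}$ for $t\ge1$, with a larger $C$.

\step{2}{Conclusion}
Let $t\ge3$ and $L'=C't$, with $C'$ large. If $L\le L'$, apply Lemma~\ref{l:free} to $\mu$. Otherwise apply it to $\mu'$ and use Step 1. In both cases $|\mu_{1+t}(0)|\lesssim te^{-mt/4}$. Since $\pi$ is arbitrary, the same holds at every point.

In particular $\int_0^\infty\|\mu_t^-\|_\infty dt\lesssim1$, and \eqref{e:U} follows from \eqref{e:FK}. Writing $U_{t,0}=U_{t,1}U_{1,0}$ gives $q_t\lesssim e^{-2mt}$ for $t\ge1$. Together with Lemma~\ref{l:apriori}, this proves \eqref{e:qg} and the last assertion.

For \eqref{e:sync}, use It\^o's isometry. By \eqref{e:U}, times $s\le t-T/2$ contribute $O(\int_{T/2}^\infty S_{2r}(0)\,dr)$. For later times, \eqref{e:FK} gives $|U_{t,s}-S_{t-s}|\lesssim(t-s)e^{-cT/2}S_{t-s}$.
\end{proof}

\section{Large $N$ limit of the dynamics}\label{s:dyn}

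For a random variable $X$ and a number $\alpha>0$, we write $X\prec\alpha$ if $\|X\|_{L^r(\Omega)}\le C_r\alpha$ for every $r<\infty$. The constants $C_r$ are understood to be independent of $N$, $L$, time, position and component indices. We use the unit balls $B_z$, the weight $\rho$ and the local norms $[\,\cdot\,]_z$ of Appendix~\ref{s:app}. In this section the exponent in $[\,\cdot\,]_z$ is $\vartheta=\frac14$.

Fix $\pi$ as in Theorem~\ref{t:mf} and a possibly random $\phi\in(\bC^{-\kappa})^N$. The solution of \eqref{e:Psi} is $\Psi=\sqrt N\,u+G$, where
\[
u_t=N^{-1/2}U_{t,0}\phi,\qquad G_i(t)=\int_0^tU_{t,s}\,\xi_i(ds).
\]
The mismatch between $\phi$ and $\pi$ is measured by $\theta=|u|^2-q$.

\begin{proposition}\label{p:main}
Suppose that $N^{-1/2}\le\eps\le1$ and $\theta_t(x)\prec\eps\tau^{-1/4}$. Then, for every $p<\infty$,
\[
\|\Phi(t)-\Psi(t)\|_{L^p(B)}\prec\eps\sqrt N.
\]
The constants depend only on $m,\lambda,b,p$ and the constants in the hypothesis.
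\end{proposition}

\begin{proof}[Proof of Theorem~\ref{t:1}]
For the empirical measure we have $\theta=0$, so \eqref{e:t1} is the case $\eps=N^{-1/2}$. By \eqref{e:qg} and by \eqref{e:sync} with $T=t$, we have $\frac1N\E|\Psi(t,x)-Z(t,x)|^2\lesssim e^{-ct}$. This gives \eqref{e:gen}.
\end{proof}

The rest of this section proves Proposition~\ref{p:main}. Note that $u_t(x)\prec\tau^{-1/2}$ by \eqref{e:qg}.

\subsection{A Gaussian corrector}
The expansion of the nonlinearity around $\Psi$ contains the term $2(u\cdot G)u$. For large data it is of order $1/t$, which is not integrable, so we absorb it into the Gaussian part. Let $\tilde U$ be the propagator of $\LL+\lambda\mu+2\lambda\,u\otimes u$ on $\R^N$-valued functions, and put
\[
g(t)=N^{-1/2}\int_0^t\tilde U_{t,s}\,\xi(ds),\qquad h=g-N^{-1/2}G,\qquad w=N^{-1/2}\Phi-u-g.
\]
Thus $\Phi-\Psi=\sqrt N(w+h)$.

Since $u\otimes u\ge0$, the matrix Feynman--Kac formula gives $\|\tilde U_{t,s}(x,y)\|_{op}\le U_{t,s}(x,y)$. Conditionally on $\phi$, the field $g$ is Gaussian, and by \eqref{e:U} its covariance matrix satisfies
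\begin{equation}\label{e:Sigma}
\|\Sigma_t(x,y)\|_{op}\lesssim N^{-1}\sC(x-y).
\end{equation}
Let $\|\cdot\|_1$ denote the trace norm, and define
\[
R_t(x)=\int_0^t\!\!\int\Big(\tilde U_{t,s}(x,y)\tilde U_{t,s}(x,y)^T-U_{t,s}(x,y)^2\,\Id\Big)dy\,ds.
\]

\begin{lemma}\label{l:corr}
We have $h_t(x)\prec N^{-1/2}$ and $\|R_t(x)\|_1\prec1$.
\end{lemma}

\begin{proof}
Put $\Lambda(s,t)=\int_s^t\tau(r)^{-1}dr\le\log(t/s)+t-s$. By Duhamel's formula,
\[
\|\tilde U_{t,s}(x,y)-U_{t,s}(x,y)\Id\|_1\lesssim\int_s^t\!\!\int S_{t-r}(x-x')|u_r(x')|^2S_{r-s}(x'-y)\,dx'dr\prec S_{t-s}(x-y)\Lambda(s,t).
\]
Hence both $N\E[|h_t(x)|^2\mid\phi]$ and $\|R_t(x)\|_1$ are
\[
\prec\int_0^tS_{2(t-s)}(0)\big(\Lambda+\Lambda^2\big)(s,t)\,ds.
\]
This integral is bounded uniformly in $t$, because $\int_0^t(t-s)^{-1}\log^j(t/s)\,ds$ is finite and independent of $t$ for $j=1,2$. As $h$ is conditionally Gaussian, the lemma follows.
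\end{proof}

\subsection{The remainder equation}
In this section, Wick products of $g$ are taken with respect to its own conditional covariance. For a Gaussian vector $g$ with covariance $\Sigma$ and any vector $y$,
\begin{align*}
|y+g|^2(y+g)={}&|y|^2y+2(y\cdot g)y+|y|^2g+\Wick{|g|^2}y+2\Wick{g\otimes g}y+\Wick{|g|^2g}\\
&+(\tr\Sigma+2\Sigma)(y+g).
\end{align*}
We apply this identity to the mollified fields, with $y=u+w$, and then remove the mollification. For $t>0$ the kernel $N\Sigma_t-\sC\,\Id$ is Lipschitz, by the same argument as for $D_t$, and it equals $\gamma\,\Id+R$ on the diagonal. The last term above, the counterterm and the term involving $b$ therefore combine to
\[
(\gamma+\Gamma/N)(y+g),\qquad\Gamma=(2\gamma+b+\tr R)\Id+2R,\qquad\|\Gamma_t(x)\|_{op}\prec\ell(t).
\]
Now subtract the equation $\LL(u+g)=-\lambda\mu(u+g)-2\lambda(u\cdot g)u+N^{-1/2}\xi$ and use $\mu=|u|^2-\theta+\gamma$. The result is
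\begin{equation}\label{e:w}
\begin{aligned}
-\lambda^{-1}\LL w={}&\big(|u|^2+\gamma+|w|^2+2(u+g)\cdot w\big)w+|w|^2(u+g)+2\mathbb Mw\\
&+\big(2u\cdot g+\Wick{|g|^2}+\Gamma/N\big)w+f,
\end{aligned}
\end{equation}
where
\begin{gather*}
\mathbb M=u\otimes u+u\otimes g+g\otimes u+\Wick{g\otimes g},\\
f=\Wick{|g|^2}u+2\Wick{g\otimes g}u+\Wick{|g|^2g}+(\theta+\Gamma/N)(u+g).
\end{gather*}
For fixed $N$ and $L$, almost surely, each of $\LL\Phi-\xi$, $\LL u$ and $\sqrt N\LL g-\xi$ lies in $L^{10}_{loc}([0,\infty);\bC^{-1/4})$. By Schauder estimates, $w\in C([0,\infty);\bC^{5/4})$ with $w(0)=0$. This regularity justifies the energy identities below.

Split $g=\bar g+g'$, where $g'$ is the contribution of the noise on $[(t-\frac1N)_+,t]$. Then $\bar g$ is a function, and $\bar g$ and $g'$ are conditionally independent. Set
\[
\hat g=3g-2\bar g,\qquad\cM=\big(2u\cdot g+\Wick{|g|^2}\big)\Id+\Gamma/N+2\big(\mathbb M-(u+\bar g)\otimes(u+\bar g)\big).
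\]
With $\alpha=(u+\bar g)\cdot w$, the scalar product of the right side of \eqref{e:w} with $w$ equals
\[
\big(2\alpha^2+2\alpha|w|^2\big)+\big(|u|^2|w|^2+(u\cdot w)|w|^2\big)+|w|^4+\gamma|w|^2+(\hat g\cdot w)|w|^2+w\cdot\cM w+f\cdot w.
\]
The first bracket is at least $-\frac12|w|^4$, and the second is at least $-\frac14|w|^4$. Therefore, in the sense of distributions,
\begin{equation}\label{e:point}
-\lambda^{-1}w\cdot\LL w\ge\tfrac14|w|^4+\gamma|w|^2+(\hat g\cdot w)|w|^2+w\cdot\cM w+f\cdot w.
\end{equation}

\begin{lemma}\label{l:stoch}
We have
\[
[f]_z\prec\eps\tau^{-3/4},\qquad[\cM]_z\prec N^{-1/32}\tau^{-1/2},\qquad[\hat g]_z\prec1.
\]
Moreover, there is $M_0=M_0(m,\lambda)$ such that $\PP([\hat g]_z>M_0)\le e^{-cN}$.
\end{lemma}

\begin{proof}
We apply Lemma~\ref{l:gauss}. By Wick's theorem and \eqref{e:Sigma}, the conditional correlations $\E[X(x)\cdot X(y)\mid\phi]$ obey the following bounds, up to constants, where $\sC=\sC(x-y)$:
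\[
\begin{array}{c|c|c|c|c|c}
X&g&u\cdot g&\Wick{|g|^2}&\Wick{|g|^2}u\ \text{ or }\ \Wick{g\otimes g}u&\Wick{|g|^2g}\\ \hline
&\sC&|u(x)||u(y)|\,\sC/N&\sC^2/N&|u(x)||u(y)|\,\sC^2/N&\sC^3/N
\end{array}
\]
Indeed, each contraction contributes $O(\sC/N)$ and each closed index loop contributes a factor $N$. For example, the last entry is $2\tr\Sigma\,\tr(\Sigma\Sigma^T)+4\tr(\Sigma\Sigma^T\Sigma)$. The terms containing $\theta$ or $\Gamma$ are products of a $\phi$-measurable function with $u$ or $g$. The largest is $\theta u\prec\eps\tau^{-3/4}$. This proves the bounds on $f$, on $\hat g$, and on the first two terms of $\cM$.

For the remaining term, write
\[
\mathbb M-(u+\bar g)\otimes(u+\bar g)=(u+\bar g)\otimes g'+g'\otimes(u+\bar g)+\Wick{g'\otimes g'}-\E[\bar g\otimes\bar g\mid\phi].
\]
The last matrix has operator norm $O(N^{-1}\log(eN))$. The covariance of $g'$ satisfies \eqref{e:Sigma} with $\sC$ replaced by $\sC_N=\int_0^{1/N}S_{2r}\,dr$. So the other terms have Hilbert--Schmidt correlations bounded by $C(|u(x)||u(y)|+\sC)\sC_N$. Since $\|\sC_N\|_{L^{16}(\{|x|\le2\})}\lesssim N^{-1/16}$, the bound on $\cM$ follows.

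Finally, freeze $\phi$. The mean of $[\hat g]_z$ is bounded by a constant. This norm is the supremum of the Gaussian variables $2^{-j/4}e\cdot\Delta_j(\chi_z\hat g)(x)$ over $j$, $x$ and unit vectors $e$. By \eqref{e:Sigma} their variances are $O(1/N)$. Gaussian concentration gives the last claim.
\end{proof}

\subsection{Uniform in time estimate}

\begin{proof}[Proof of Proposition~\ref{p:main}]
Fix an integer $n\ge1$ and put $\cE(t)=\int_{\R^2}\rho|w|^{2n}$. By Lemma~\ref{l:corr} it suffices to prove that $\E\cE(t)\lesssim\eps^{2n}$ for each $n$, uniformly in $t$ and in the centre of $\rho$.

\step{1}{Energy balance}
Define
\[
\sA_z^2=\int_{B_z}|w|^{2n},\qquad\sD_z^2=\int_{B_z}|w|^{2n-2}\big(|w|^2+|\nabla w|^2\big),\qquad\sQ_z^2=\int_{B_z}|w|^{2n+2}.
\]
H\"older's inequality, and the Gagliardo--Nirenberg inequality for $|w|^n$, give
\begin{equation}\label{e:GN}
\sA_z^{1+1/n}\lesssim\sQ_z\lesssim\sA_z\sD_z^{1/n},\qquad\sA_z\le\sD_z.
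\end{equation}
Test \eqref{e:point} with $\rho|w|^{2n-2}$. Since $|\nabla\rho|^2\le\frac m2\rho^2$, the term containing $\nabla\rho$ is absorbed by half of the gradient term and a quarter of the mass term. We obtain
\begin{equation}\label{e:energy}
\frac1{2n}\dot\cE+\frac m2\cE\le\lambda\|\gamma_t\|_\infty\cE+\sum_z\rho(z)\Big(C\mathsf T_z-c_0\big(\sD_z^2+\sQ_z^2\big)\Big),
\end{equation}
where, omitting the index $z$,
\[
\mathsf T=[\hat g]\,\sQ\sD^{1/4}\sA^{3/4}+[\cM]\,\sD^{1/4}\sA^{7/4}+[f]\,\sD^{1/4}\sA^{7/4-1/n}.
\]
To get this form of $\mathsf T$, apply \eqref{e:dual} to the three functions
\[
|w|^{2n}w,\qquad|w|^{2n-2}w\otimes w,\qquad|w|^{2n-2}w.
\]
Up to constants, their $L^1(B_z)$ norms are at most $\sQ\sA$, $\sA^2$, $\sA^{2-1/n}$, and their $W^{1,1}(B_z)$ norms are at most $\sQ\sD$, $\sA\sD$, $\sA^{1-1/n}\sD$.

\step{2}{Estimates for $\mathsf T$}
Let $\delta>0$ be small. By Young's inequality, the third term of $\mathsf T$ is at most
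\[
\delta\sD^2+\tau^{-6/7}\Big(\delta\sA^2+C\big(\tau^{3/4}[f]\big)^{2n}\Big).
\]
The second term is at most
\[
\delta\sD^2+C[\cM]^{8/7}\sA^2\le\delta\sD^2+\delta\tau^{-6/7}\sA^2+\Lambda_1\sA^2,\qquad\Lambda_1=C[\cM]^{8/7}\1\big\{C[\cM]^{8/7}>\delta\tau^{-6/7}\big\}.
\]
The first term is at most $\delta(\sQ^2+\sD^2)+C[\hat g]^{8/3}\sA^2$. By \eqref{e:GN} it is also at most $C[\hat g]\sA^{1/n}\sD^2$. Choose a constant $\sA_0>0$ with $CM_0\sA_0^{1/n}\le\delta$. Then the first term is at most
\[
\delta(\sQ^2+\sD^2)+\big(\Lambda_2+C\1\{\sA>\sA_0\}\big)\sA^2,\qquad\Lambda_2=C[\hat g]^{8/3}\1\{[\hat g]>M_0\}.
\]

Since $\tau^{3/4}[\cM]\prec N^{-1/32}\tau^{1/4}$, Markov's inequality with a high moment gives $\E\Lambda_1^{n+1}\lesssim N^{-n}$, uniformly in $t$. The same bound holds for $\Lambda_2$ by Lemma~\ref{l:stoch}. By \eqref{e:GN}, any $\Lambda\ge0$ satisfies $\Lambda\sA^2\le\delta\sQ^2+C\Lambda^{n+1}$. We use this for $\Lambda_1$ and $\Lambda_2$. For the indicator term we may either use it or not. Taking $\delta$ small, we arrive at
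\begin{equation}\label{e:local}
C\mathsf T_z-c_0\big(\sD_z^2+\sQ_z^2\big)\le C\1_{\{t<1\}}\tau^{-6/7}\sA_z^2+C\1\{\sA_z>\sA_0\}\min(\sA_z^2,1)+\cR_z,
\end{equation}
where $\cR_z\ge0$ and $\E\cR_z\lesssim\tau^{-6/7}\eps^{2n}$.

\step{3}{Bounded time intervals}
By \eqref{e:qg}, \eqref{e:energy} and \eqref{e:local},
\[
\dot\cE\lesssim\tau^{-6/7}\cE+\sum_z\rho(z)\cR_z.
\]
The coefficient of $\cE$ is deterministic and locally integrable. Applying Gronwall's inequality pathwise and then taking expectations gives
\begin{equation}\label{e:finite}
\E\cE(t)\le Ce^{Ct}\eps^{2n}.
\end{equation}
This holds for every $n$. When $\theta=0$, the constants depend only on $m,\lambda,b,n$.

\step{4}{Restarting the mean-field equation}
We claim that there is a constant $T$ such that
\begin{equation}\label{e:small}
\PP(\sA_z(t)>\sA_0)\lesssim\eps^{2n}\qquad\text{for all }t\ge T\text{ and all }z.
\end{equation}
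Let $t\ge T\ge2$, and condition on the data and on the noise up to time $t-T$. On $[t-T,t]$, the process $\Phi$ solves \eqref{e:Phi} with the deterministic datum $\Phi(t-T)$. Let $\Psi'=\sqrt N\,u'+G'$ be the corresponding solution of \eqref{e:Psi}, with $\pi$ the empirical measure of this datum. Put $G^0=\int_{t-T}^tS_{t-s}\,\xi(ds)$. At time $t$,
\[
w=\frac{\Phi-\Psi'}{\sqrt N}-h+u'-u+\frac{G'-G^0}{\sqrt N}-\frac{G-G^0}{\sqrt N}.
\]
We estimate these terms in turn.

For the restarted system $\theta=0$. By \eqref{e:finite} and Lemma~\ref{l:corr}, the first two terms are therefore $\prec N^{-1/2}$ in $L^{2n}(B_z)$, with constants depending on $T$.

By \eqref{e:qg}, we have $|u'|+|u|\le Ce^{-cT}+|\theta|^{1/2}$.

At each point, the components of $G-G^0$ are i.i.d.\ centred Gaussians of variance at most $Ce^{-cT}$, by \eqref{e:sync}. The same is true of $G'-G^0$ under the conditioning. By Gaussian concentration, each of the last two terms has norm at most $Ce^{-cT}$ plus a variable that is $\prec N^{-1/2}$.

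Altogether,
\[
\sA_z^{1/n}=\|w(t)\|_{L^{2n}(B_z)}\le C_1e^{-cT}+X,\qquad X\prec\eps^{1/2},
\]
where $C_1$ does not depend on $T$. Fix $T$ with $2C_1e^{-cT}\le\sA_0^{1/n}$. Markov's inequality now proves \eqref{e:small}.

\step{5}{Large times}
Increase $T$ so that also $\lambda\|\gamma_t\|_\infty\le m/4$ for $t\ge T$. For such $t$, \eqref{e:energy} and \eqref{e:local} give
\[
\dot\cE+\frac{nm}2\cE\lesssim\sum_z\rho(z)\big(\cR_z+\1\{\sA_z>\sA_0\}\big).
\]
By \eqref{e:small}, the right side has expectation $O(\eps^{2n})$. Integrating from $T$ and using \eqref{e:finite} completes the proof.
\end{proof}

\section{Sharp rates for components and marginals}\label{s:marg}

We now work under the assumptions of Theorem~\ref{t:2}, and constants may depend on $(A_r)$. Fix $\beta\in(0,\frac13]$ with $a+\beta<1$, and use the exponent $\vartheta=3\beta/4$ in $[\,\cdot\,]_z$. Put $\omega=\omega(t)=\tau^{-1/32}$. Wick products again refer to $\sC$.

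The difference $v=\Phi-\Psi$ satisfies
\begin{equation}\label{e:v}
v_i(t)=-\lambda\int_0^tU_{t,s}\cN_i(s)\,ds,\qquad\cN_i=\zeta_i+\frac2N\sum_j\Wick{\Psi_i\Psi_j}v_j+\cN_i',
\end{equation}
where
\begin{gather*}
\zeta_i=\frac1N\sum_j\big(\Wick{\Psi_j^2\Psi_i}-\mu\Psi_i\big)+\frac bN\Psi_i,\qquad\eta=\frac1N\sum_j\big(\Wick{\Psi_j^2}-\mu\big)+\frac bN,\\
\cN_i'=\eta v_i+\frac1N\Big(2(\Psi\cdot v)v_i+|v|^2(\Psi_i+v_i)\Big).
\end{gather*}

\subsection{Estimates for a single component}

\begin{lemma}\label{l:Psi}
The hypothesis of Proposition~\ref{p:main} holds with $\eps=N^{-1/2}$. Moreover $[\Psi_i]_z+[\Wick{\Psi_i\Psi_j}]_z\prec\omega$, and for every $J\subset\{1,\dots,N\}$,
\[
\Big[\sum_{j\in J}\big(\Wick{\Psi_j^2}-\mu\big)\Big]_z+\Big[\sum_{j\in J}\big(\Wick{\Psi_j^2\Psi_i}-\mu\Psi_i\big)\Big]_z\prec|J|^{1/2}\omega.
\]
\end{lemma}

\begin{proof}
By Theorem~\ref{t:mf}, $\|\mu_t\|_\infty\lesssim\tau^{-2\kappa}e^{-ct}$. Duhamel's formula and \eqref{e:data} then give $U_{t,0}\phi_i(x)\prec\tau^{-\kappa}$. Since $\theta$ is an average of centred i.i.d.\ variables, the Marcinkiewicz--Zygmund inequality yields $\theta_t(x)\prec N^{-1/2}\tau^{-2\kappa}$.

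A Wick monomial of degree at most three in $\Psi$ is a polynomial in the $U_{t,0}\phi_i$, in $\gamma$, and in the Wick products of the $G_i$ relative to their own covariance. That covariance is $O(\sC)$ by \eqref{e:U}. By Lemma~\ref{l:gauss}, such a monomial, and also $\mu\Psi_i$, is $\prec\tau^{-3\kappa}\le\omega$ in $[\,\cdot\,]_z$, for every positive exponent $\vartheta$.

In the two sums, the terms with $j\ne i$ are independent and centred given $(\phi_i,\xi_i)$. Apply the Marcinkiewicz--Zygmund inequality to each Littlewood--Paley block at each point, and conclude by Besov embedding as in Lemma~\ref{l:gauss}.
\end{proof}

\begin{lemma}\label{l:comp}
The estimate \eqref{e:strong} holds. Moreover
\begin{gather*}
\|v_i\|_{\bC^{1/2}(B_z)}\prec N^{-1/2}\tau^{1/2},\qquad[\zeta_i]_z\prec N^{-1/2}\omega,\\
[\cN_i-\zeta_i]_z\prec N^{-1/2}\omega\tau^{1/2},\qquad[\cN_i']_z\prec N^{-1}\omega\tau^{1/2}.
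\end{gather*}
\end{lemma}

\begin{proof}
\step{1}{Regularity of the vector $v$}
By Lemma~\ref{l:Psi}, we have $[\zeta_i]_z+[\eta]_z\prec N^{-1/2}\omega$. For the vector and matrix valued objects it gives $[\zeta]_z\prec\omega$, $[\Psi]_z\prec N^{1/2}\omega$ and $[\Wick{\Psi\otimes\Psi}]_z\prec N\omega$. By \eqref{e:prod}, with norms of $v$ taken on $B_z$,
\[
[\cN]_z\lesssim[\zeta]_z+\Big([\eta]_z+\tfrac1N[\Wick{\Psi\otimes\Psi}]_z+\tfrac1N[\Psi]_z\|v\|_\infty\Big)\|v\|_{\bC^{1/3}}+\|v\|_\infty^3.
\]
Proposition~\ref{p:main} gives $\|v\|_{L^{100}(B_z)}\prec1$. We interpolate between $L^{100}$ and $\bC^{1/2}$. The power of $\|v\|_{\bC^{1/2}}$ is $\frac1{26}$ for the norm $L^\infty$ and $\frac{53}{78}$ for the norm $\bC^{1/3}$. Hence, for any $\delta>0$,
\[
[\cN]_z\le\cR_z\big(1+\|v\|_{\bC^{1/2}(B_z)}\big)^{3/4}\le\delta\big(1+\|v\|_{\bC^{1/2}(B_z)}\big)+C_\delta\cR_z^4,\qquad\cR_z\prec\omega.
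\]
By \eqref{e:smooth},
\[
\|v(t)\|_{\bC^{1/2}_\rho}\le C\int_0^t\tau(t-s)^{-3/8}e^{-m(t-s)/2}\Big(\delta\|v(s)\|_{\bC^{1/2}_\rho}+\cR(s)\Big)ds,\qquad\cR\prec\tau^{-1/8}.
\]
The left side is almost surely locally bounded in $t$. For small $\delta$, iteration removes the term containing $\delta$, at the cost of replacing $m/2$ by $m/4$. Thus $\|v\|_{\bC^{1/2}(B_z)}\prec\tau^{1/2}$.

\step{2}{One component}
The vector $(\Wick{\Psi_i\Psi_j})_{j\le N}$ is $\prec N^{1/2}\omega$ in $[\,\cdot\,]_z$. Using Step 1 and $\|v_i\|\le\|v\|$ in \eqref{e:v}, we get the bound on $\cN_i-\zeta_i$. Hence $[\cN_i]_z\prec N^{-1/2}\omega$, and \eqref{e:smooth} gives the bound on $v_i$. Inserting the latter into the definition of $\cN_i'$ gives the bound on $\cN_i'$.

Finally, \eqref{e:smooth} and Cauchy--Schwarz in time yield
\[
\sup_{T\le t\le T+1}\|v_i(t)\|_{\bC^{1/2}_\rho}^2\lesssim\int_0^{T+1}e^{-m(T-s)/2}\|\cN_i(s)\|^2_{\bC^{-1/4}_\rho}ds\prec N^{-1}.
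\]
This is \eqref{e:strong}.
\end{proof}

\subsection{The conditional drift}
For $J\subset\{1,\dots,N\}$, let $\E_J$ be the conditional expectation given the data $\phi_j$ and the noises $\xi_j|_{t>0}$ with $j\in J$. Put $I=\{1,\dots,k\}$ and $\epsilon_k=\sqrt k/N$.

\begin{lemma}\label{l:cond}
For $i\in I$,
\[
\|\E_I\zeta_i\|_{H^{-\beta}_\rho}\prec\omega\epsilon_k,\qquad\|\E_I(\cN_i-\zeta_i)\|_{H^{-\beta}_\rho}\prec\omega\tau^{1/2}\epsilon_k.
\]
\end{lemma}

\begin{proof}
If $k>N/2$ or $N<4$, then $\epsilon_k\gtrsim N^{-1/2}$ and Lemma~\ref{l:comp} suffices. Assume from now on that $k\le N/2$ and $N\ge4$. In $\E_I\zeta_i$ only the summands with index in $I$ survive, so the first bound follows from Lemma~\ref{l:Psi}.

For $j\notin I$ put $\bar v_j=\E_{I\cup\{j\}}v_j$. The solution of \eqref{e:Phi} is equivariant under permutations of the components. Hence the pairs $(\Psi_j,\bar v_j)$, $j\notin I$, are i.i.d.\ under $\E_I$. Write $\tn F_{\alpha,r}=(\E_I\|F\|^r_{H^\alpha_\rho})^{1/r}$. The main task is to show that
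\begin{equation}\label{e:vbar}
\tn{\bar v_j}_{1/3,3/2}\prec\tau^{1/2}\epsilon_k.
\end{equation}

\step{1}{An approximately closed equation}
Fix distinct $j,l\notin I$ and put $r_j=\E_{I\cup\{j,l\}}v_l-\bar v_l$. As $j$ ranges over the $N-k-1$ admissible indices, the $r_j$ are orthogonal projections of $v_l$ onto mutually orthogonal subspaces, for the norm $\tn\cdot_{1/3,2}$. By symmetry they have equal norms. Bessel's inequality and Lemma~\ref{l:comp} give
\begin{equation}\label{e:r}
\tn{r_j}_{1/3,2}\le(N-k-1)^{-1/2}\tn{v_l}_{1/3,2}\prec N^{-1}.
\end{equation}
Set $c_{N,k}=2(N-k-1)/N\in[0,2]$. By symmetry again,
\[
\E_{I\cup\{j\}}\cN_j=c_{N,k}\E_{I\cup\{j\}}[\Psi_j\Psi_l\bar v_l]+\mathcal S_j,
\]
where
\[
\mathcal S_j=\E_{I\cup\{j\}}\Big[\zeta_j+\cN_j'+\frac2N\sum_{i\in I\cup\{j\}}\Wick{\Psi_j\Psi_i}v_i+c_{N,k}\Psi_j\Psi_lr_j\Big].
\]
After conditioning, the first three terms are respectively $\prec\omega\epsilon_k$, $\prec\omega N^{-1}$ and $\prec\omega kN^{-3/2}$, by Lemmas~\ref{l:Psi} and~\ref{l:comp}. For the last term we use \eqref{e:prod}, \eqref{e:r} and H\"older's inequality with $\frac16+\frac12=\frac23$. Thus $\tn{\mathcal S_j}_{-1/3,3/2}\prec\omega\epsilon_k$.

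Write $\bar v_j=e_j+y_j$, with $e_j(t)=-\lambda\int_0^tU_{t,s}\mathcal S_j(s)\,ds$. By \eqref{e:smooth}, $e_j$ satisfies the bound in \eqref{e:vbar}. The remaining part solves
\begin{equation}\label{e:y}
(\LL+\lambda\mu)y_j=-\lambda c_{N,k}\Big(\E_{I\cup\{j\}}[\Psi_j\Psi_ly_l]+\mathcal T_j\Big),\qquad\mathcal T_j=\E_{I\cup\{j\}}[\Psi_j\Psi_le_l],
\end{equation}
with $y_j(0)=0$. Under $\E_I$, the variable $e_l$ is independent of $(\phi_j,\xi_j)$. Hence
\[
\|\chi_z\mathcal T_j\|_{H^{-1/3}}\lesssim\Big(\E_{\{j\}}[\Psi_j\Psi_l]_z^3\Big)^{1/3}\Big(\E_I\|e_l\|_{H^{1/3}(B_z)}^{3/2}\Big)^{2/3},
\]
and so $\tn{\mathcal T_j}_{-1/3,2}\prec\omega\epsilon_k$. In the same way,
\begin{equation}\label{e:yy}
\tn{\E_{I\cup\{j\}}[\Psi_j\Psi_ly_l]}_{-1/3,2}\lesssim\omega\tn{y_j}_{1/3,2}.
\end{equation}

\step{2}{Linear stability}
By Lemma~\ref{l:comp}, the right side of \eqref{e:y} is locally square integrable in time with values in $L^2(\Omega;H^{-1/3}_\rho)$. We may therefore test the equation with $\rho y_j$ and apply $\E_I$. The mean-field term has a sign, because conditional independence gives
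\[
\E_I\langle\Psi_j\Psi_l,\rho\,y_jy_l\rangle=\lim_{\delta\to0}\int\rho\,\big(\E_I[\Psi_{j,\delta}\,y_j]\big)^2\ge0.
\]
Consequently $\mathcal Y=\E_I\int\rho y_j^2$ satisfies
\[
\dot{\mathcal Y}+\frac m2\mathcal Y+c\tn{y_j}_{1,2}^2\le2\lambda\|\mu_t\|_\infty\mathcal Y+C\tn{\mathcal T_j}_{-1/3,2}^2.
\]
Since $\int_0^\infty\|\mu_t\|_\infty dt\lesssim1$, Gronwall's inequality gives
\[
\int_0^te^{-m(t-s)/2}\tn{y_j(s)}_{1,2}^2\,ds\prec\tau^{15/16}\epsilon_k^2.
\]
Now use Duhamel's formula for \eqref{e:y}, together with \eqref{e:smooth} and \eqref{e:yy}:
\[
\tn{y_j(t)}_{1/3,2}\lesssim\int_0^t\tau(t-s)^{-1/3}e^{-m(t-s)/2}\Big(\omega(s)\tn{y_j(s)}_{1,2}+\tn{\mathcal T_j(s)}_{-1/3,2}\Big)ds.
\]
By Cauchy--Schwarz in time this is $\prec\tau^{1/2}\epsilon_k$, which proves \eqref{e:vbar}.

\step{3}{Conclusion}
For $i\in I$ and any $j\notin I$,
\[
\E_I(\cN_i-\zeta_i)=\E_I\Big[\cN_i'+\frac2N\sum_{i'\in I}\Wick{\Psi_i\Psi_{i'}}v_{i'}\Big]+\frac{2(N-k)}N\,\E_I[\Psi_i\Psi_j\bar v_j].
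\]
The first term satisfies the required bound by Lemmas~\ref{l:Psi} and~\ref{l:comp}. For the second, use \eqref{e:prod}, \eqref{e:vbar} and the conditional H\"older inequality with exponents $(3,\frac32)$.
\end{proof}

Denote the first $k$ components by a superscript $I$. Summing squares over $i\in I$, we have shown that
\begin{equation}\label{e:block}
\begin{gathered}
\|v^I\|_{H^0_\rho}\prec\tau^{1/2}\sqrt{k/N},\qquad\|\cN^I\|_{H^{-\beta}_\rho}\prec\omega\sqrt{k/N},\\
\|\E_I\cN^I\|_{H^{-\beta}_\rho}\prec\omega\,k/N,\qquad\|\E_I(\cN^I-\zeta^I)\|_{H^{-\beta}_\rho}\prec\omega\tau^{1/2}k/N.
\end{gathered}
\end{equation}

\subsection{The Wasserstein estimate}

\begin{proof}[Proof of \eqref{e:weak}]
We may assume $p>1$. Let $p'$ be the conjugate exponent, and centre $\rho$ at the centre of $B$.

\step{1}{Reduction to finite dimensions}
Choose $\varphi_1,\varphi_2,\ldots\in C_c^\infty(B)$, orthonormal in $H^{-a}(\R^2)$ and with span dense in $C_c^\infty(B)$. For any distribution $F$ we have $\|F\|^2_{H^a(B)}=\sum_j\langle F,\varphi_j\rangle^2$, where both sides may be infinite. Let $\mathsf PF=(\langle F_i,\varphi_j\rangle)_{i\le k,\,j\le n}$. The costs $|\mathsf P(F-F')|$ are continuous and increase with $n$, and the set of couplings of two given laws is compact. Hence $\mathbb W_{p,a}$ is the supremum over $n$ of the Euclidean Wasserstein distances $W_p$ between the images under $\mathsf P$. It suffices to bound these uniformly in $n$.

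Fix $t>0$ and, for $0\le s\le t$, put
\begin{equation}\label{e:X}
X_s=\mathsf P\big(\Psi^I(t)+U_{t,s}v^I(s)\big),\qquad V_s=\dot X_s=-\lambda\,\mathsf PU_{t,s}\cN^I(s).
\end{equation}
Then $X_0=\mathsf P\Psi^I(t)$ and $X_t=\mathsf P\Phi^I(t)$.

\step{2}{Gaussian smoothing}
Let $\mathcal F_s$ be generated by the data and the noise up to time $s$. Given $\mathcal F_s$, the vectors $X_0$ and $X_s$ are Gaussian with the same covariance. We realize the difference of their means by a shift of the noise.

Let $Y_r=U_{r,s}v^I(s)$ and $s'=\max(s,t-1)$. Let $\chi$ be a smooth periodic cutoff with bounded derivatives, equal to $1$ on $B$ and supported within distance $1$ of $B+L\Z^2$. On $[s',t]$ define
\[
\mathsf u_r=(\LL+\lambda\mu)\Big(\frac{r-s'}{t-s'}\chi Y_r\Big)=\frac{\chi Y_r}{t-s'}-\frac{r-s'}{t-s'}\big(2\nabla\chi\cdot\nabla Y_r+Y_r\Delta\chi\big).
\]
Then $\int_{s'}^tU_{t,r}\mathsf u_r\,dr=\chi Y_t$, which equals $Y_t$ on $B$. The weighted energy inequality for the linear equation gives
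\[
\|\mathsf u\|_{L^2([s',t]\times\T_L^2)}\le\mathsf h_s:=C\tau(t-s)^{-1/2}\|v^I(s)\|_{H^0_\rho}.
\]
Let $q_0,q_1$ be the conditional densities of $X_0,X_s$ with respect to a common measure. By the Cameron--Martin theorem, under either law $\log(q_1/q_0)$ is Gaussian, with variance at most $\mathsf h_s^2$ and mean of modulus at most $\mathsf h_s^2/2$. Also $|q_1-q_0|\le(q_0+q_1)\min(1,|\log(q_1/q_0)|)$. For a bounded vector field $F$, H\"older's inequality therefore gives
\[
\big|\E[F(X_s)-F(X_0)\mid\mathcal F_s]\big|\lesssim\mathsf h_s\Big(\E\big[|F(X_s)|^{p'}+|F(X_0)|^{p'}\,\big|\,\mathcal F_s\big]\Big)^{1/p'}.
\]
The variable $V_s$ is $\mathcal F_s$-measurable, and $\E_IF(X_0)=F(X_0)$. It follows that
\[
\big|\E[F(X_s)\cdot V_s]\big|\lesssim\Big(\|\E_IV_s\|_{L^p(\Omega)}+\|\mathsf h_sV_s\|_{L^p(\Omega)}\Big)\Big(\|F(X_0)\|_{L^{p'}(\Omega)}+\|F(X_s)\|_{L^{p'}(\Omega)}\Big).
\]
By \eqref{e:block} and \eqref{e:smooth}, the first factor is at most $C\frac kN\mathsf w(s)$, where
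\[
\mathsf w(s)=e^{-m(t-s)/2}\Big(\tau(t-s)^{-(a+\beta)/2}\omega(s)+\tau(t-s)^{-(1+a+\beta)/2}\Big).
\]
Since $a+\beta<1$, the integral $\bar{\mathsf w}=\int_0^t\mathsf w(s)\,ds$ is bounded uniformly in $t$.

\step{3}{Transport}
Introduce the probability measure
\[
\sigma=\frac12\Law(X_0)+\frac1{2\bar{\mathsf w}}\int_0^t\mathsf w(s)\Law(X_s)\,ds.
\]
By Step 2 and Jensen's inequality, for every $s\le t$,
\[
\Big|\int_0^s\E[F(X_r)\cdot V_r]\,dr\Big|\lesssim\frac kN\|F\|_{L^{p'}(\sigma)}.
\]
By duality, $\Law(X_s)-\Law(X_0)=-\operatorname{div}(J_s\sigma)$ for a vector field with $\|J_s\|_{L^p(\sigma)}\lesssim k/N$. Averaging in $s$, we see that each of the measures $\sigma_0=\Law(X_0)$ and $\sigma_0=\Law(X_t)$ satisfies
\[
\sigma-\sigma_0=-\operatorname{div}(J\sigma)\quad\text{for some $J$ with}\quad\|J\|_{L^p(\sigma)}\lesssim k/N.
\]
We finish with the argument of \cite{Pe,Le}. The curve $\sigma_r=r\sigma+(1-r)\sigma_0$ solves the continuity equation with velocity $J\,d\sigma/d\sigma_r$. Since $\sigma_r\ge r\sigma$, this velocity has $L^p(\sigma_r)$ norm at most $r^{-1/p'}\|J\|_{L^p(\sigma)}$. The distance $W_p$ between the endpoints of such a curve is at most the time integral of this norm \cite[Theorem 8.3.1]{AGS}. Thus $W_p(\sigma_0,\sigma)\lesssim k/N$ for both choices of $\sigma_0$, and the triangle inequality gives \eqref{e:weak}.
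\end{proof}

\section{Optimality and invariant measures}\label{s:opt}

For the free field $\pi=\nu$, the choice $\mu=0$ solves \eqref{e:fix}, because then $q_t=\int_t^\infty S_{2r}(0)\,dr=-\gamma_t$. Hence $U_{t,s}=S_{t-s}$, and $\Psi=Z$ when $\phi=Z(0)$. Condition \eqref{e:data} holds uniformly in $L$.

\begin{proof}[Proof of Theorem~\ref{t:3}]
A hat denotes the integral over $\T_1^2$. Since $B$ contains a unit square, $|\hat F|\le\|F\|_{L^2(B)}$. The vector $X=\hat Z^I(t)$ has law $\cN(0,\varsigma^2\Id_k)$, with $\varsigma^2=1/(2m)$.

Put $r_k=\varsigma\sqrt{k+2}$. Fix a smooth function $\psi:\R\to[0,1]$ that vanishes on $(-\infty,0]$ and equals $1$ on $[\varsigma,\infty)$. Define $F(x)=\int_0^{|x|}\psi(r-r_k)\,dr$ on $\R^k$. Then $|\nabla F|\le1$ and $\|\nabla^2F\|_{op}\lesssim1$, uniformly in $k$.

Let $t\le1$. Interpolating as in \eqref{e:X},
\[
\E F(\hat\Phi^I(t))-\E F(X)=-\lambda\int_0^te^{-m(t-s)}\,\E\Big[\nabla F\big(X+e^{-m(t-s)}\hat v^I(s)\big)\cdot\hat\cN^I(s)\Big]ds.
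\]
By \eqref{e:block}, the expectation in the integrand equals $\E[\nabla F(X)\cdot\hat\zeta^I(s)]+O(s^{1/4}k/N)$.

The conditional expectation of a Wick monomial in a Gaussian field is the Wick monomial of the conditional expectations. Here $\E[Z_j(s,x)\mid X]$ equals $e^{-m(t-s)}X_j$ for $j\le k$ and vanishes for $j>k$. Therefore
\[
\E[\hat\zeta^I(s)\mid X]=N^{-1}e^{-3m(t-s)}\big(|X|^2-r_k^2\big)X.
\]
Furthermore,
\[
\E\big[(|X|^2-r_k^2)\,X\cdot\nabla F(X)\big]\ge2\varsigma r_k^2\,\PP(|X|\ge r_k+\varsigma)\ge ck,
\]
because this probability is positive for each $k$ and has a positive limit by the central limit theorem. We conclude that
\[
\E F(X)-\E F(\hat\Phi^I(t))\ge\big(ct-Ct^{5/4}\big)\frac kN.
\]
Since $F$ is $1$-Lipschitz, a small $t=t_*$ gives the first bound. For $k=N$ it implies
\[
c^2\le\E\|\Phi(t_*)-Z(t_*)\|^2_{L^2(B)}=N\,\E\|\Phi_1(t_*)-Z_1(t_*)\|_{L^2(B)}^2,
\]
which is the second bound.
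\end{proof}

\begin{proof}[Proof of Corollary~\ref{c:inv}]
For fixed $N$ and $L$, the dynamics \eqref{e:Phi} is strong Feller and irreducible. It therefore has a unique invariant measure $\nu^N$, and $\Law(\Phi(t))\to\nu^N$ as $t\to\infty$; see \cite[Section 1 and Lemma 5.7]{SSZZ}. Apply \eqref{e:weak} with $\pi=\nu$. By Step 1 of its proof, $\mathbb W_{p,a}$ is lower semicontinuous under convergence in law. Letting $t\to\infty$ gives the first assertion. The second follows in the same way as $L\to\infty$, since the free fields on the tori converge to the free field on the plane.
\end{proof}

\appendix
\section{Notation and Besov spaces}\label{s:app}

We write $\alpha\lesssim\alpha'$ if $\alpha\le C\alpha'$. The Littlewood--Paley blocks are denoted by $\Delta_j$. The space $\bC^\alpha$ is the closure of the smooth functions in $B^\alpha_{\infty,\infty}$, and $H^\alpha=B^\alpha_{2,2}$. On a ball we use the restriction norms. For vector fields the Euclidean norm is placed inside the function space norm. For matrix fields we use the operator norm, and its dual norm for test functions. The inequalities \eqref{e:dual}--\eqref{e:smooth} rest on convolution with scalar kernels, so their constants do not depend on the dimension of the target.

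For $z\in\Z^2$, let $B_z$ be the unit ball centred at $z$. Let $\chi_z=\chi_0(\cdot-z)\in C_c^\infty(B_z)$ be a partition of unity. For $0<\vartheta\le\frac14$, put $[f]_z=\|\chi_zf\|_{\bC^{-\vartheta}(\R^2)}$. Duality and interpolation \cite[Lemma A.5]{SSZZ} give
\begin{equation}\label{e:dual}
|\langle\chi_zf,F\rangle|\lesssim[f]_z\|F\|_{L^1(B_z)}^{1-\vartheta}\|F\|_{W^{1,1}(B_z)}^\vartheta.
\end{equation}
The paraproduct estimates \cite[Chapter 2]{BCD} give, for $\vartheta<\beta\le\frac13$,
\begin{equation}\label{e:prod}
[fF]_z\lesssim[f]_z\|F\|_{\bC^{1/3}(B_z)},\qquad\|\chi_zfF\|_{H^{-\beta}}\lesssim[f]_z\|F\|_{H^{1/3}(B_z)}.
\end{equation}

The weight is $\rho(x)=(1+\delta_0^2|x-x_0|^2)^{-3}$. Its centre $x_0$ is arbitrary, and $\delta_0\le1$ is fixed so that $|\nabla\rho|^2\le\frac m2\rho^2$. Set
\[
\|F\|_{\bC^\alpha_\rho}=\sum_z\rho(z)\|\chi_zF\|_{\bC^\alpha},\qquad\|F\|_{H^\alpha_\rho}^2=\sum_z\rho(z)\|\chi_zF\|_{H^\alpha}^2.
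\]
Since $\sum_z\rho(z)^{1/2}\lesssim1$, a moment bound on local norms that is uniform in $z$ is equivalent to the same bound on weighted norms, uniform in $x_0$. We use this without comment.

Suppose that $\|\mu_t\|_\infty\lesssim\tau^{-2\kappa}e^{-ct}$. Then, for $0<\alpha\le\frac13$ and $0\le\alpha'<1$,
\begin{equation}\label{e:smooth}
\|U_{t,s}F\|_{X^{\alpha'}_\rho}\lesssim\tau(t-s)^{-(\alpha+\alpha')/2}e^{-m(t-s)/2}\|F\|_{X^{-\alpha}_\rho},\qquad X\in\{H,\bC\}.
\end{equation}
For $S_{t-s}$ this is the usual smoothing estimate, which holds with any exponential rate below $m$ because the weight is polynomial. For $U_{t,s}$, use $U_{t,s}=S_{t-s}-\lambda\int_s^tS_{t-r}\mu_rU_{r,s}\,dr$. Gronwall's inequality first gives the bound in the weighted $L^2$ or $L^\infty$ norm. Inserting that bound into the same formula gives \eqref{e:smooth}.

\begin{lemma}\label{l:gauss}
Let $f$ be a random distribution with values in a Euclidean space. Suppose that, conditionally on $\phi$, it belongs to a Wiener chaos of order at most three, and that
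\[
\big|\E[f(x)\cdot f(y)\mid\phi]\big|\le A(x)A(y)\,\mathsf k(x-y),\qquad A(x)\prec\alpha.
\]
Then $[f]_z\prec\alpha\|\mathsf k\|^{1/2}_{L^{2/\vartheta}(\{|x|\le2\})}$, with constants independent of the dimension.
\end{lemma}

\begin{proof}
Let $K_j$ be the kernel of $\Delta_j$, and let $\|\mathsf k\|$ be the norm in the statement. By Minkowski's and Young's inequalities,
\begin{align*}
\E\big[|\Delta_j(\chi_zf)(x)|^2\mid\phi\big]&\prec\alpha^2\iint|K_j(x-y)\chi_z(y)|\,|K_j(x-y')\chi_z(y')|\,\mathsf k(y-y')\,dy\,dy'\\
&\lesssim\alpha^2\,2^{j\vartheta}\|\mathsf k\|\,(1+|x-z|)^{-6}.
\end{align*}
Hypercontractivity for Hilbert space valued chaos gives
\[
\Delta_j(\chi_zf)(x)\prec\alpha\,2^{j\vartheta/2}\|\mathsf k\|^{1/2}(1+|x-z|)^{-3}.
\]
The claim follows from the embedding $B^{-3\vartheta/4}_{r,r}\subset\bC^{-\vartheta}$ for $r>8/\vartheta$.
\end{proof}

\end{document}
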